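\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{para}[Theorem]{}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\base}{base}
\DeclareMathOperator{\shape}{shape}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Fin}{Fin}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bbP}{\mathbb P}
\newcommand{\rs}{{\restriction}}
\newcommand{\cat}{{}^\frown}

\title{Linear Extensions Without Ultrafilters}
\author{Claude}
\date{Autonomous unpublished manuscript}

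\begin{document}
\maketitle

Szpilrajn's theorem \cite{Szp}, also called the Order Extension Principle (OE), says that every partial order extends to a linear order. It is usually proved with Zorn's Lemma or with an ultrafilter. Can any nonprincipal ultrafilter be recovered from it? We show that the answer is no, even with the Axiom of Dependent Choices (DC). If ZF is consistent, then so is ZF+DC together with both of the following statements.

(1) Every partial order extends to a linear order.

(2) Every ultrafilter on every set is principal, and no finitely additive probability measure on $\cP(\omega)$ vanishes on singletons. In particular, the Hahn--Banach Theorem fails.

Mathias \cite{Mat} proved that OE is strictly stronger than the statement that every set can be linearly ordered. Felgner and Truss \cite{FT} proved that it is strictly weaker than the Boolean Prime Ideal Theorem. Models without ultrafilters or measures go back to Feferman \cite{Fef}, Blass \cite{Bla}, and Pincus and Solovay \cite{PS}. The problem of combining (1) with the absence of ultrafilters also arises in social choice theory, where OE is the classical source of equitable welfare orders (\cite{Sve}, \cite{FS2}). It has been solved for special classes of orders. Serafin \cite{Ser}, using the methods of Larson and Zapletal \cite{LZ}, treated the tranquil Borel preorders, and Fatalini and Serafin \cite{FS1} treated the funicular preorders. Both obtain models of ZF+DC with no nonprincipal ultrafilter on $\omega$. As far as we know, it has remained open even over ZF whether the full principle implies the existence of such an ultrafilter, or the Hahn--Banach Theorem (that is, whether Form 49 of \cite{HR} implies Form 70 or Form 52).

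Our argument has a parallel in the work of Blackadar, Farah, and Karagila \cite{BFK} on Hilbert spaces. Over what they call a Cohen-finite set $X$, closing a finite set under an operator produces a finite set. Questions about arbitrary operators are thereby reduced to finite pieces, and $\cB(\ell^2(X))$ is shown to be stably finite without the help of a trace \cite[\S\S5.4, 8.1]{BFK}. Sets with prescribed behavior are obtained as generic copies of suitable countable structures \cite[\S10]{BFK}. We take two similar steps, with linear extensions in the role of stable finiteness and measures in the role of traces. Our structure has finite closures, and these confine the simplest differences between two sets to a finite piece. This makes a lexicographic comparison possible.

Three ingredients are borrowed. The structure is a sparse graph of the kind invented by Hrushovski \cite{Hru}. The obstruction to measures is a variant of the counting argument for the non-amenability of automorphism groups of such graphs, found in the paper of Evans, Hubi\v cka, and Ne\v set\v ril \cite{EHN}. To obtain DC we use Pincus's tower of generic enumerations (\cite{Pin}; see also \cite{HS}).

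{\bf Caution:} Sections \ref{S.Graphs}--\ref{S.Measures} take place in ZF. The classes $M_\beta$ that appear there are defined by restricting the parameters in definitions. They are not transitive, so ``$Z\in M_\beta$'' and ``$Z\subseteq M_\beta$'' are independent conditions.

\tableofcontents

\subsection*{Brief Summary}
Section~\ref{S.Graphs} contains the finite combinatorics, of which Lemma~\ref{L.Shape} is the main point. In Section~\ref{S.Towers} we isolate a hypothesis on the universe, the existence of a generic tower. In Section~\ref{S.Differences} we deduce from it the Finite Difference Theorem (Theorem~\ref{T.Difference}), and in Section~\ref{S.OE} we deduce OE (Theorem~\ref{T.OE}). Section~\ref{S.Measures} shows that the same hypothesis excludes measures on $\omega$, and gives an application to Hilbert spaces (Proposition~\ref{P.Hilbert}). Generic towers are constructed in Section~\ref{S.Models}, where the result announced above is Theorem~\ref{T.Main}. Section~\ref{S.Problems} lists two questions.

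\section{Sparse Graphs and Finite Closures}\label{S.Graphs}

By a \emph{graph} we mean a simple graph in which each edge has one of five colors $0,\dots,4$. Sets of vertices carry the induced structure. For a finite set $Y$ of vertices put
\[
\delta(Y)=2|Y|-(\text{the number of edges inside }Y).
\]
Counting edges gives $\delta(Y\cup Y')+\delta(Y\cap Y')\le\delta(Y)+\delta(Y')$.

\begin{Definition}
Let $\Gamma$ be a graph.
\begin{enumerate}
\item[(i)] A set $P\subseteq\Gamma$ is \emph{closed}, written $P\sqsubseteq\Gamma$, if it is finite and $\delta(Y)>\delta(P)$ for every finite $Y$ with $P\subsetneq Y\subseteq\Gamma$.
\item[(ii)] $\Gamma$ is \emph{sparse} if $\emptyset\sqsubseteq\Gamma$ and every finite subset of $\Gamma$ is contained in a closed set.
\item[(iii)] $\Gamma$ is the \emph{free amalgam} of $\Gamma_1$ and $\Gamma_2$ if $\Gamma=\Gamma_1\cup\Gamma_2$ and every edge lies inside $\Gamma_1$ or inside $\Gamma_2$.
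\end{enumerate}
\end{Definition}

The next two propositions are standard in the theory of these graphs.

\begin{Proposition}\label{P.Closed}
Let $\Gamma$ be a graph.
\begin{enumerate}
\item[(i)] If $P\sqsubseteq\Gamma$ and $Y\not\subseteq P$ is finite, then $\delta(Y\cap P)<\delta(Y)$. The relation $\sqsubseteq$ is transitive, and the intersection of two closed sets is closed.
\item[(ii)] If $\Gamma$ is sparse, every finite $Y$ lies in a least closed set $\cl(Y)$, and $\delta(\cl(Y))\le\delta(Y')$ for every finite $Y'\supseteq Y$.
\item[(iii)] If $\Gamma$ is the free amalgam of finite graphs $\Gamma_1,\Gamma_2$, and $\Gamma_1\cap\Gamma_2\subseteq P\sqsubseteq\Gamma_1$, then $P\cup\Gamma_2\sqsubseteq\Gamma$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) We have $\delta(Y)-\delta(Y\cap P)\ge\delta(Y\cup P)-\delta(P)>0$. If $P\sqsubseteq R\sqsubseteq\Gamma$ and $P\subsetneq Y$, then $\delta(P)\le\delta(Y\cap R)\le\delta(Y)$, and at least one inequality is strict. This is transitivity. If $P$ and $R$ are closed, the first assertion gives $P\cap R\sqsubseteq R$, so $P\cap R$ is closed.

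(ii) The least closed superset exists by (i). Since $\delta\ge0$, it attains a minimum on the finite supersets of $Y$. By (i), every minimizer is contained in $\cl(Y)$. A maximal minimizer is closed, and therefore equals $\cl(Y)$.

(iii) If $Y\supsetneq P\cup\Gamma_2$, then $\delta(Y)-\delta(P\cup\Gamma_2)=\delta(Y\cap\Gamma_1)-\delta(P)>0$.
\end{proof}

\begin{Definition}
Let $\Sigma$ be the family of all sets of at most two colors. A \emph{cover} of a graph $\Gamma$ is a function $f\colon\Gamma\to\Sigma$ such that the color of each edge $uv$ belongs to $f(u)\cup f(v)$.
\end{Definition}

\begin{Proposition}\label{P.Cover}
If $J$ is a finite graph and $J_0\sqsubseteq J$, then every cover of $J_0$ extends to a cover of $J$.
\end{Proposition}

\begin{proof}
Let $E$ be a nonempty set of edges, none of them inside $J_0$, and let $T$ be the set of their endpoints outside $J_0$. From $\delta(J_0\cup T)>\delta(J_0)$ we get $|E|<2|T|$. By the finite marriage theorem, each edge not inside $J_0$ can be assigned to one of its endpoints outside $J_0$ so that no vertex receives more than two edges. Give each vertex outside $J_0$ the colors of the edges it receives.
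\end{proof}

\subsection*{Bases and Shapes}
For the rest of this section we work in a fixed sparse graph.

\begin{para}\label{Free}
Closed sets $C$ and $R$ are \emph{free over} $Q$ if $C\cap R=Q$, and $C\cup R$ is closed and is the free amalgam of $C$ and $R$. By \ref{P.Closed}(iii), this remains true if either of the two sets is replaced by a closed subset containing $Q$.
\end{para}

\begin{Definition}
Let $S$ and $P$ be closed, and put $D=\cl(S\cup P)\setminus P$. Define
\begin{align*}
\base(S/P)&=\cl\bigl((S\cap P)\cup\{v\in P: v\text{ has a neighbor in }D\}\bigr),\\
\shape(S/P)&=\bigl(\delta(S)+\delta(P)-\delta(P\cup D),\ |D|\bigr).
\end{align*}
\end{Definition}

The base is a subset of $P$. Since $\delta(P\cup D)\le\delta(S\cup P)\le\delta(S)+\delta(P)$, the shape belongs to $\omega\times\omega$. We well-order shapes lexicographically.

\begin{Lemma}\label{L.Shape}
Let $S$, $P$, $Q$, and $R$ be closed.
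\begin{enumerate}
\item[(i)] If $Q=\base(S/P)$, then $\cl(S\cup Q)$ and $P$ are free over $Q$. Moreover $\base(S/Q)=Q$ and $\shape(S/Q)=\shape(S/P)$.
\item[(ii)] Suppose $\base(S/Q)=Q$, and $\cl(S\cup Q)$ and $R$ are free over $Q$. If $P\subseteq R$ and $Q\not\subseteq P$, then $\shape(S/P)<\shape(S/Q)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $D=\cl(S\cup P)\setminus P$. The closed set $P\cup D$ is the free amalgam of $P$ and $Q\cup D$. Thus $Q\cup D$ is closed by \ref{P.Closed}(iii), and it contains $C=\cl(S\cup Q)$. By \ref{P.Closed}(iii) again, $C\cup P$ is closed. It contains $S\cup P$, hence $D$, and so $C=Q\cup D$. The remaining assertions hold because $S\cap Q=S\cap P$ and the edges from $D$ to $Q$ are exactly the edges from $D$ to $P$.

(ii) Let $D=\cl(S\cup Q)\setminus Q$. The set $R\cup D$ is closed and contains $S\cup P$. Hence $\cl(S\cup P)=P'\cup D'$ with $P\subseteq P'\subseteq R$ and $D'\subseteq D$. We have
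\begin{align*}
\delta(P'\cup D')-\delta(P)&\ge\delta(P'\cup D')-\delta(P')\\
&\ge\delta(Q\cup D')-\delta(Q)\\
&\ge\delta(Q\cup D)-\delta(Q).
\end{align*}
The first inequality holds because $P$ is closed. The second holds because every edge from $D'$ to $P'$ ends in $Q$. The third follows from \ref{P.Closed}(ii), since $S\cup Q\subseteq Q\cup D'$.

If one of the inequalities is strict, then $\shape(S/P)$ has the smaller first coordinate. Otherwise the first coordinates agree, $P'=P$, and every edge from $D'$ to $Q$ ends in $P$. The second coordinates are then $|D'|$ and $|D|$. If $D'=D$, then $P$ contains all neighbors of $D$ in $Q$, and also $S\cap Q\subseteq(P\cup D)\cap R=P$. This gives $Q=\base(S/Q)\subseteq P$, contrary to the hypothesis. So $|D'|<|D|$.
\end{proof}

\section{Generic Towers}\label{S.Towers}

\begin{Definition}\label{D.Tower}
A \emph{tower} of height $\kappa$, where $\kappa$ is a nonzero ordinal, is a sequence $\fA=(A_\beta)_{\beta<\kappa}$ of pairwise disjoint infinite sparse graphs with the following properties. Write $A_{<\beta}=\bigcup_{\alpha<\beta}A_\alpha$ and $A=A_{<\kappa}$.
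\begin{enumerate}
\item[(i)] Each vertex $v\in A_\beta$ is a function from $\omega$ to $\Sigma\times(\{0,1\}\cup A_{<\beta})$. We write $v(i)=(v^0(i),v^1(i))$.
\item[(ii)] If $v\in A_\beta$, then $A_{<\beta}\subseteq\ran v^1$.
\item[(iii)] The map $v\mapsto\{i:v^1(i)=0\}$ is an injection of $A$ into $\cP(\omega)$.
\end{enumerate}
\end{Definition}

By (iii), $A$ has a canonical linear order. We write $\bar S$ for the increasing enumeration of a finite $S\subseteq A$. The set $\Fin(A)$ of finite subsets of $A$ also has a canonical injection into $\cP(\omega)$, and hence a canonical linear order.

\begin{para}\label{Definable}
Fix a tower. From now on \emph{definable} means definable from $\fA$ and ordinals. By the usual treatment of ordinal definability \cite[Chapter 13]{Jech}, there is a definable class function $t$ such that the sets definable from a finite sequence $w$ of vertices are exactly the sets $t(\gamma,w)$, with $\gamma$ an ordinal. For $\beta\le\kappa$, let $M_\beta$ be the class of sets definable from finitely many vertices in $A_{<\beta}$. Thus $M_0$ is the class of definable sets, and $M_\lambda=\bigcup_{\beta<\lambda}M_\beta$ for limit $\lambda$.

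The following notions refer to a fixed \emph{level} $\beta<\kappa$, and ``closed'' means closed in $A_\beta$. A closed set $S$ \emph{supports} $u$ if $u$ is definable from finitely many vertices in $S\cup A_{<\beta}$. So $u$ has a support if and only if $u\in M_{\beta+1}$, and $\emptyset$ supports $u$ if and only if $u\in M_\beta$. If $S\ne\emptyset$, then by \ref{D.Tower}(ii) every set supported by $S$ has the form $t(\gamma,\bar S)$. We call the least such $\gamma$ its \emph{index} over $S$.
\end{para}

\begin{Definition}
A \emph{tuple} is an injection $b\colon J\to A_\beta$ with closed range, where $J\subseteq\omega$ is finite. We also regard it as a finite sequence. A \emph{pattern} is a triple $\pi=(J,n,\rho)$, where $J$ is a sparse graph on a finite subset of $\omega$, $n\in\omega$, and
\[
\rho\colon J\times n\to\Sigma\times(\{0,1\}\cup A_{<\beta}).
\]
A tuple $b$ \emph{realizes} $\pi$ if
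\begin{enumerate}
\item[(i)] $b$ is an isomorphism of $J$ onto $\ran b$;
\item[(ii)] $b(j)(i)=\rho(j,i)$ for $j\in J$ and $i<n$;
\item[(iii)] $j\mapsto b(j)^0(i)$ is a cover of $J$ for every $i\ge n$.
\end{enumerate}
For $J_0\subseteq J$ we write $\pi\rs J_0=(J_0,n,\rho\rs(J_0\times n))$.
\end{Definition}

\begin{Definition}
Suppose $\pi$ is a pattern on $J$, $J_0\sqsubseteq J$, and $b_0$ realizes $\pi\rs J_0$. The set $U$ of realizations of $\pi$ that extend $b_0$ is a \emph{cell over} $Q=\ran b_0$. If $R\supseteq Q$ is closed, we say that $b\in U$ is \emph{free from} $R$ when $\ran b$ and $R$ are free over $Q$.
\end{Definition}

Patterns belong to $M_\beta$, so a cell over $Q$ is supported by $Q$.

\begin{Definition}
The tower is \emph{generic} if (G1) holds, and (G2) and (G3) hold at every level $\beta<\kappa$.
\begin{enumerate}
\item[(G1)] Every set belongs to $M_\kappa$.
\item[(G2)] If a tuple $b$ belongs to a set $Y\in M_\beta$, then $b$ realizes a pattern all of whose realizations belong to $Y$.
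\item[(G3)] If $U$ is a cell over $Q$ and $R\supseteq Q$ is closed, then some $b\in U$ is free from $R$.
\end{enumerate}
\end{Definition}

Property (G2) is modeled on the continuity lemma of Halpern and L\'evy \cite{HL} for Cohen's model. \emph{Until the end of Section~\ref{S.Measures} we assume that $\fA$ is a generic tower.} The consistency of this assumption is proved in Section~\ref{S.Models}.

\begin{para}\label{AlmostAll}
Let $U$ be a cell over $Q$. A property holds for \emph{almost all} $b\in U$ if there is a closed $R\supseteq Q$ such that it holds for all $b\in U$ free from $R$. By \ref{Free}, $R$ may always be enlarged. Together with (G3), this shows that the sets containing almost all elements of $U$ form a proper filter on $U$.
\end{para}

\begin{Lemma}\label{L.Continuity}
Let $b$ be a tuple such that $\ran b$ and a closed set $R$ are free over $Q$. If $b\in Y$ and $R$ supports $Y$, then there is a cell $U$ over $Q$, with $b\in U$, such that every element of $U$ free from $R$ belongs to $Y$.
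\end{Lemma}

\begin{proof}
Let $J$ be the domain of $b$. Extend $b$ to a tuple $b^+$ with domain $J^+$ and range $\ran b\cup R$. Let $J_0$ and $J_R$ be the preimages of $Q$ and $R$. Write $Y=t(\gamma,(b^+\rs J_R)\cat w)$, with $w$ a sequence from $A_{<\beta}$. The set of tuples $d$ with domain $J^+$ such that
\[
d\rs J\in t(\gamma,(d\rs J_R)\cat w)
\]
belongs to $M_\beta$ and contains $b^+$. Let $\pi$ be a pattern given by (G2), and let $U$ be the cell of realizations of $\pi\rs J$ extending $b\rs J_0$.

If $b'\in U$ is free from $R$, then $d=b'\cup(b^+\rs J_R)$ is an isomorphism of $J^+$ onto the closed set $\ran b'\cup R$. Every edge of $J^+$ lies inside $J$ or inside $J_R$, so $d$ realizes $\pi$. Hence $b'\in Y$.
\end{proof}

\section{Where Two Sets First Differ}\label{S.Differences}

We keep the level $\beta$ fixed. There is no reason for the symmetric difference of two sets to have a first element. We therefore test sets against families of elements parametrized by cells.

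\begin{Definition}
A \emph{tag} is a quadruple $\tau=(Q,U,K,F)$ supported by $Q$, where $U$ is a cell over $Q$ whose pattern has graph $J$, $K\sqsubseteq J$, and $F$ is a function with domain $U$. We require that for each $b\in U$ the closed set $S=b[K]$ satisfy
\[
S\text{ supports }F(b),\qquad \ran b=\cl(S\cup Q),\qquad \base(S/Q)=Q.
\]
The \emph{base} of $\tau$ is $Q$, and its \emph{shape} is $\shape(b[K]/Q)$. We say that $\tau$ is a \emph{tag of} a set $Z$ if $F(b)\in Z$ for almost all $b\in U$.
\end{Definition}

Closures of subsets of $\ran b$ can be computed inside $\ran b\cong J$. So the last two requirements and the shape do not depend on the choice of $b\in U$. A tag of $Z$ is a tag of every superset of $Z$. By \ref{AlmostAll}, disjoint sets have no tag in common.

\begin{Lemma}\label{L.Tag}
Suppose $y\in Z$, $S$ supports $y$, and $P$ supports $Z$. Then $Z$ has a tag of shape $\shape(S/P)$.
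\end{Lemma}

\begin{proof}
Let $Q=\base(S/P)$, let $b$ be a tuple with range $\cl(S\cup Q)$, and let $K=b^{-1}[S]$. Write $y=t(\gamma,(b\rs K)\cat w)$ with $w$ from $A_{<\beta}$. For tuples $b'$ with the same domain as $b$, put $F(b')=t(\gamma,(b'\rs K)\cat w)$.

The set $\{b':F(b')\in Z\}$ contains $b$ and is supported by $P$. By \ref{L.Shape}(i), $\ran b$ and $P$ are free over $Q$. So \ref{L.Continuity} gives a cell $U\ni b$ over $Q$ such that $F(b')\in Z$ for almost all $b'\in U$. By \ref{L.Shape}(i), $(Q,U,K,F\rs U)$ is a tag of the required shape.
\end{proof}

\begin{Theorem}[Finite Difference Theorem]\label{T.Difference}
Let $Z$ and $Z'$ be subsets of $M_{\beta+1}$, both supported by $P$.
\begin{enumerate}
\item[(i)] If $Z\not\subseteq Z'$, then some tag of $Z$ is not a tag of $Z'$.
\item[(ii)] If $\tau$ has least shape among the tags of exactly one of $Z$ and $Z'$, then the base of $\tau$ is contained in the finite set $P$.
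\end{enumerate}
\end{Theorem}

\begin{proof}
For (i), apply \ref{L.Tag} to $Z\setminus Z'$.

(ii) Say $\tau=(Q,U,K,F)$ is a tag of $Z$ and not of $Z'$. Choose a closed $R\supseteq Q\cup P$ such that $F(b)\in Z$ for all $b\in U$ free from $R$. Since $\tau$ is not a tag of $Z'$, one of these $b$ has $F(b)\in Z\setminus Z'$. The set $S=b[K]$ supports $F(b)$. By \ref{L.Tag}, $Z\setminus Z'$ has a tag of shape $\shape(S/P)$, and this is a tag of $Z$ and not of $Z'$. If $Q\not\subseteq P$, its shape is smaller than that of $\tau$ by \ref{L.Shape}(ii), a contradiction.
\end{proof}

\begin{Corollary}\label{C.Support}
Every $u\in M_{\beta+1}$ has a least support at level $\beta$. There is a definable injection of the universe into $\mathrm{Ord}\times\Fin(A)$, and hence a definable linear order of the universe.
\end{Corollary}

\begin{proof}
By \ref{L.Tag}, $\{u\}$ has tags. Let $\tau=(Q,U,K,F)$ be one of least shape. By \ref{T.Difference}(ii), applied to $\{u\}$ and $\emptyset$, every support of $u$ contains $Q$. On the other hand, $u$ is the unique set equal to $F(b)$ for almost all $b\in U$. So $u$ is definable from $\tau$, and $Q$ supports $u$.

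If $u\in M_0$, put $S=\emptyset$. Otherwise, by (G1), $u\in M_{\beta+1}\setminus M_\beta$ for a unique $\beta$. Let $S$ be the least support of $u$ at that level, which is nonempty. In either case send $u$ to $(\gamma,S)$, where $\gamma$ is least such that $u=t(\gamma,\bar S)$.
\end{proof}

Tags with empty base need separate treatment, since for $\beta>0$ we have no definable well-ordering of them. We first deal with the sets that have none.

\begin{Definition}
A set $Z$ is \emph{thin} (at level $\beta$) if $Z\in M_{\beta+1}$, $Z\subseteq M_{\beta+1}$, and every tag of $Z$ has nonempty base.
\end{Definition}

\begin{Corollary}\label{C.Thin}
The class of thin sets has a definable linear order extending inclusion.
\end{Corollary}

\begin{proof}
Order the tags with nonempty base first by shape, then by base in the linear order of $\Fin(A)$, and then by index over the base. This is a definable linear order.

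Let $Z\ne Z'$ be thin. By \ref{T.Difference}(i), some tag is a tag of exactly one of them. There is a first such tag: shapes are well-ordered, only finitely many bases occur with the least shape by \ref{T.Difference}(ii), and indices are ordinals. Put $Z$ before $Z'$ if this first tag is a tag of $Z'$. This is comparison of characteristic functions at their first difference, so it is a linear order. It extends inclusion because a tag of a set is a tag of each superset.
\end{proof}

\section{Linear Extensions}\label{S.OE}

We extend orders by induction on the level. The next lemma uses the inductive hypothesis to dispose of the tags with empty base. An \emph{up-set} of a poset is an upward closed subset.

\begin{Lemma}\label{L.Cuts}
Let $\beta<\kappa$, and let $(X,<)$ be a definable poset with $X\subseteq M_{\beta+1}$. Let $\cW$ be the set of up-sets of $X$ that belong to $M_\beta$. Suppose $\preceq$ is a definable linear order of $\cW$ such that $W\supseteq W'$ implies $W\preceq W'$. For $x\in X$ put
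\begin{align*}
c(x)&=\{W'\in\cW: W'\preceq W\text{ for some }W\in\cW\text{ with }x\in W\},\\
Z_x&=\{y\in X: y<x\text{ and }c(y)=c(x)\}.
\end{align*}
Then $Z_x$ is thin at level $\beta$.
\end{Lemma}

\begin{proof}
The set $Z_x$ is contained in $X$ and definable from $x$, so only the condition on tags needs proof. Suppose $(\emptyset,U,K,F)$ is a tag of $Z_x$. Then $U$ and $F$ belong to $M_\beta$. Hence
\[
W_0=\{z\in X: F(b)\in X\text{ and }F(b)<z\text{ for almost all }b\in U\}
\]
belongs to $\cW$, and $x\in W_0$. Choose $y\in Z_x\cap\ran F$. Since $W_0\in c(x)=c(y)$, there is $W\in\cW$ with $y\in W$ and $W_0\preceq W$.

The set $\{b\in U:F(b)\in W\}$ is nonempty and belongs to $M_\beta$. By (G2) it contains a cell $U'$ over $\emptyset$. By (G3), $U'$ has elements free from any given closed set. So each $z\in W_0$ lies above $F(b)$ for some $b\in U'$, and therefore $z\in W$. Thus $W\supseteq W_0$, which gives $W\preceq W_0$. It follows that $W=W_0$, and so
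\[
F[U']\subseteq W_0.
\]

Take $b_1\in U'$. Since $F(b_1)\in W_0$, (G3) gives $b_2\in U'$ that is free from $\ran b_1$ and satisfies $F(b_2)<F(b_1)$. Apply \ref{L.Continuity} to $b_1$, with $R=\ran b_2$. We obtain a cell $U_1$ over $\emptyset$ such that every $b\in U_1$ free from $\ran b_2$ belongs to $U$ and satisfies $F(b_2)<F(b)$.

But $F(b_2)\in W_0$ as well. So there is a closed $R'\supseteq\ran b_2$ such that $F(b)<F(b_2)$ for every $b\in U$ free from $R'$. By (G3) some $b\in U_1$ is free from $R'$, and it satisfies both inequalities. This is a contradiction.
\end{proof}

\begin{Theorem}\label{T.OE}
If there is a generic tower, then every partial order extends to a linear order.
\end{Theorem}

\begin{proof}
We prove the following by induction on $\beta\le\kappa$. It is a first-order statement by \ref{Definable}.
\begin{quote}
$(*_\beta)$ Every definable poset $(X,<)$ with $X\subseteq M_\beta$ has a definable linear extension.
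\end{quote}
This suffices. Indeed, any poset embeds, by $x\mapsto\{y:y\le x\}$, into the definable poset $(V_\theta,\subsetneq)$ for some $\theta$, and $(*_\kappa)$ applies to the latter by (G1).

\smallskip\noindent\emph{The case $\beta=0$.} Here $X$ has a definable well-ordering. Compare the characteristic functions of the sets $\{y:y\le x\}$ lexicographically.

\smallskip\noindent\emph{Successor steps.} Assume $(*_\beta)$, and let $X\subseteq M_{\beta+1}$. The poset $(\cW,\supsetneq)$ of \ref{L.Cuts} is definable and contained in $M_\beta$. So $(*_\beta)$ provides an order $\preceq$ as required there. The sets $c(x)$ are initial segments of $\preceq$, and are therefore linearly ordered by inclusion. The sets $Z_x$ are thin.

Compare elements $x$ of $X$ first by $c(x)$, then by $Z_x$ in the order of \ref{C.Thin}, and finally by the order of the universe from \ref{C.Support}. This is a definable linear order. Suppose $y<x$. Every up-set containing $y$ contains $x$, so $c(y)\subseteq c(x)$. If $c(y)=c(x)$, then $Z_y\subseteq Z_x$ and $y\in Z_x\setminus Z_y$. In either case $y$ comes before $x$.

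\smallskip\noindent\emph{Limit steps.} Let $X\subseteq M_\lambda$. We define increasing partial orders $<_\alpha$ on $X$ for $\alpha\le\lambda$, starting with $<$ and taking unions at limits. The recursion will be definable, and hence so will each $<_\alpha$. By $(*_\alpha)$, the restriction of $<_\alpha$ to $X\cap M_\alpha$ has a definable linear extension. Let $\lhd_\alpha$ be the first one in the definable well-ordering of $M_0$.

The union of $<_\alpha$ and $\lhd_\alpha$ has no cycle. For a cycle would have to use a $\lhd_\alpha$-step, and contracting its runs of $<_\alpha$-steps would give a cycle in $\lhd_\alpha$. Let $<_{\alpha+1}$ be the transitive closure of this union. Any two elements of $X$ lie in some $M_\alpha$ with $\alpha<\lambda$, so $<_\lambda$ is linear.
\end{proof}

\section{Measures and Ultrafilters}\label{S.Measures}

A \emph{diffuse measure} on a set $X$ is a finitely additive probability measure on $\cP(X)$ that vanishes on singletons. A nonprincipal ultrafilter gives an example.

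\begin{Theorem}\label{T.Measure}
If there is a generic tower, then there is no diffuse measure on $\omega$.
\end{Theorem}

\begin{proof}
Suppose $\mu$ is one. By (G1) it has a support $R$ at some level $\beta$. For $v\in A_\beta$ and a color $k$ put
\[
m(v,k)=\mu\{i:k\in v^0(i)\}.
\]
Since each $v^0(i)$ has at most two elements, $\sum_{k<5}m(v,k)\le2$.

By (G3) there is a vertex $v$ such that $\{v\}$ is closed and free from $R$ over $\emptyset$. Choose $k$ with $m(v,k)<1/2$. By \ref{L.Continuity} there is a one-vertex pattern $\pi$ such that $m(u,k)<1/2$ for every vertex $u$ that realizes $\pi$ and is free from $R$.

Form a pattern by joining two copies of $\pi$ with an edge of color $k$. By (G3) it has a realization $(u,u')$ free from $R$. An edge has $\delta=3$ and a vertex has $\delta=2$, so $\{u\}$ and $\{u'\}$ are closed. Both vertices realize $\pi$, and both are free from $R$ by \ref{Free}. Thus $m(u,k)+m(u',k)<1$. But $k\in u^0(i)\cup(u')^0(i)$ for all but finitely many $i$, so this sum is at least $1$.
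\end{proof}

\begin{Corollary}\label{C.Ultra}
If there is a generic tower, then the Hahn--Banach Theorem fails, and all ultrafilters on $\omega$ and on $2^\omega$ are principal.
\end{Corollary}

\begin{proof}
The Hahn--Banach Theorem gives a linear functional on real $\ell^\infty$ dominated by $\limsup$, and hence a diffuse measure on $\omega$. It remains to consider an ultrafilter $\cU$ on $2^\omega$. Define $z\in2^\omega$ by requiring $\{x:x(i)=z(i)\}\in\cU$ for all $i$. If $\{z\}\notin\cU$, then the image of $\cU$ under $x\mapsto\min\{i:x(i)\ne z(i)\}$ is a nonprincipal ultrafilter on $\omega$.
\end{proof}

\subsection*{Towers of Height One and Hilbert Spaces}
Following \cite{BFK}, a set $X$ is \emph{CF} if it is infinite and there is no infinite sequence of distinct finite subsets of $X$. It is proved in \cite[\S8.4]{BFK} that if $X$ is CF and has no diffuse measure, then $\cB(\ell^2(X))$ is stably finite and has no tracial state. The consistency of the hypothesis, and of the conclusion, is asked for in \cite[\S11]{BFK}. A single level of our construction supplies both. This is not used in the proof of the main theorem.

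\begin{Proposition}\label{P.Hilbert}
If $\fA$ is a generic tower of height $1$, then $A$ is a CF set with no diffuse measure. Hence $\cB(\ell^2(A))$ is stably finite and has no tracial state.
\end{Proposition}

\begin{proof}
Fix a closed set $P$. Call a set \emph{basic} if it has the form $\{b(j):b\in U\}$, where $U$ is a cell over $P$ and $j$ is not one of the coordinates sent into $P$. By \ref{L.Continuity}, applied to a tuple with range $\cl(P\cup\{v\})$ and with $R=Q=P$, every subset of $A$ that is supported by $P$ and contains a vertex $v\notin P$ contains a basic set.

Each basic set contains infinitely many pairwise disjoint basic sets. To see this, let $(J,n,\rho)$ be the pattern of $U$ and take $b\in U$. For $l\ge1$, take the pattern of length $n+l$ realized by $b$, and change the second components of the last $l$ entries in row $j$ to $0,\dots,0,1$. The resulting cells over $P$ are contained in $U$, and they give disjoint basic sets. These are nonempty by (G3).

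In particular, a vertex supported by $P$ belongs to $P$. Since $A$ has a definable linear order, all terms of a sequence of finite subsets of $A$ supported by $P$ are subsets of $P$. So $A$ is CF.

Now suppose $P$ supports a diffuse measure $\mu$ on $A$. For any disjoint sequence $(Y_k)$, the function $E\mapsto\mu(\bigcup_{k\in E}Y_k)-\sum_{k\in E}\mu(Y_k)$ on $\cP(\omega)$ is nonnegative, finitely additive, and zero on singletons. It vanishes by \ref{T.Measure}, so $\mu$ is countably additive.

At level $0$ patterns are hereditarily finite, so the basic sets can be listed in a sequence $(B_k)$ supported by $P$. Let $B'_k$ be the first term contained in $B_k$ with $\mu(B'_k)<2^{-k-2}$. The set $A\setminus\bigcup_kB'_k$ is supported by $P$ and contains no basic set, so it is contained in $P$. Thus $\mu(A)\le1/2$, a contradiction.
\end{proof}

\section{Models of ZF}\label{S.Models}

We force over $L$. Let $\kappa$ be $1$ or $\omega_1$, and let $I=\kappa\times\omega$. The \emph{level} of $(\beta,k)\in I$ is $\beta$.

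\begin{Definition}
A condition $p\in\bbP$ consists of
\begin{enumerate}
\item[(i)] a sparse graph on a finite set $J_p\subseteq I$, with no edges between different levels;
\item[(ii)] a number $n_p\in\omega$ and a function $s_p\colon J_p\times n_p\to\Sigma$;
\item[(iii)] a function $e_p$ on $J_p\times n_p$ such that $e_p(j,i)$ is $0$, $1$, or an element of $J_p$ of lower level than $j$.
\end{enumerate}
Put $q\le p$ if $J_p$ is a closed induced subgraph of $J_q$, $n_p\le n_q$, $s_p\subseteq s_q$, $e_p\subseteq e_q$, and $s_q(\cdot,i)$ restricts to a cover of $J_p$ whenever $n_p\le i<n_q$. Let $\bbP_\beta$ be the set of conditions that use only levels below $\beta$. It is countable in $L$ when $\beta<\omega_1$.
\end{Definition}

\begin{para}\label{Generic}
Let $G\subseteq\bbP$ be generic. Any new element of $I$ can be added to a condition as an isolated vertex. By \ref{P.Cover}, $n_p$ can be increased, and the new values of $e_p$ can be chosen at will. Thus $G$ determines a graph on $I$ and functions $s,e$ on $I\times\omega$. The range of $e(j,\cdot)$ includes everything of lower level than $j$, and the sets $\{i:e(j,i)=0\}$ are distinct for distinct $j$. By recursion on levels, define
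\[
v_j(i)=\begin{cases}(s(j,i),e(j,i))&\text{if }e(j,i)\in\{0,1\},\\ (s(j,i),v_{e(j,i)})&\text{otherwise.}\end{cases}
\]
We call $j$ the \emph{label} of $v_j$. Let $A_\beta$ consist of the $v_j$ with $j$ of level $\beta$, with the graph copied from $I$. Each $J_p$ with $p\in G$ is closed in $I$, so $\fA=(A_\beta)_{\beta<\kappa}$ is a tower. Our model of ZF is $M=L(\fA)$.

A condition $p$ belongs to $G$ if and only if $J_p$ is a closed induced subgraph of $I$, $s_p\subseteq s$, $e_p\subseteq e$, and $s(\cdot,i)$ covers $J_p$ for all $i\ge n_p$. Indeed, these properties are clearly necessary. If they hold, then every $q\in G$ with $J_q\supseteq J_p$ and $n_q\ge n_p$ extends $p$. Note also that a finite subset of $I$ is closed if and only if its part in each level is closed in that level.

Each level-preserving permutation $\sigma\in L$ of $I$ acts on $\bbP$ by relabeling. It sends the canonical name $\dot v_j$ to $\dot v_{\sigma(j)}$, and it fixes the canonical name for $\fA$.
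\end{para}

\begin{Lemma}\label{L.Restrict}
Let $K$ be a closed subset of level $\beta$ of $I$, possibly empty. Let $\psi$ be a statement true in $M$, whose parameters are $\fA$, elements of $L$, and vertices with labels in $K$ or of level below $\beta$. Then $\psi$, written with canonical names, is forced by some $p\in G$ such that $K\subseteq J_p$ and all other elements of $J_p$ have level below $\beta$.
\end{Lemma}

\begin{proof}
Choose $p_1\in G$ forcing $\psi$, with $K\subseteq J_{p_1}$. Let $p$ be its restriction to $K$ together with the levels below $\beta$. Then $p_1\le p$, so $p\in G$.

Suppose $q\le p$ forces $\neg\psi$. After applying a permutation that fixes $K$ and the levels below $\beta$ pointwise, we may assume $J_q\cap J_{p_1}=J_p$. Let $J_r$ be the free amalgam of $J_q$ and $J_{p_1}$. Both are closed in $J_r$ by \ref{P.Closed}(iii), so $J_r$ is sparse. Put $n_r=n_q$, and keep all entries of $q$ and $p_1$. For $n_p\le i<n_q$, use \ref{P.Cover} to extend the cover $s_q(\cdot,i)\rs J_p$ to a cover of $J_{p_1}$. Let the missing values of $e_r$ be $0$. Then $r$ extends both $q$ and $p_1$, a contradiction.
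\end{proof}

\begin{Proposition}\label{P.Generic}
In $M$, the tower $\fA$ is generic.
\end{Proposition}

\begin{proof}
(G1) Every element of $L(\fA)$ is definable there from $\fA$, ordinals, and finitely many members of the transitive closure of $\fA$. Each such member is definable from finitely many vertices.

(G2) Let $b\in Y=t(\gamma,w)$, with $w$ from $A_{<\beta}$, and let $K$ be the set of labels of $\ran b$. Apply \ref{L.Restrict} to the statement $b\in t(\gamma,w)$, obtaining $p$. By \ref{Generic}, $b$ realizes a pattern $\pi$ of length $n_p$. Let $b'$ be any realization of $\pi$. Choose a finitary permutation $\sigma$ of level $\beta$ that carries the label of each $b(j)$ to that of $b'(j)$. The criterion in \ref{Generic} shows that $\sigma p\in G$. By symmetry $\sigma p$ forces $b'\in t(\gamma,w)$, so $b'\in Y$.

(G3) Let the cell be given by $\pi=(J,n,\rho)$, $J_0$, and $b_0$. Let $K_0\subseteq K$ be the sets of labels of $\ran b_0$ and $R$. Choose $q_0\in G$ with $n_{q_0}\ge n$ such that $J_{q_0}$ contains $K$ and the labels of all vertices occurring in the values of $\rho$. For every $q\le q_0$, the sets $K_0$ and $K$ are closed in $J_q$, and $s_q(\cdot,i)$ covers $K_0$ for $n\le i<n_q$.

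Given such a $q$, take a copy $J'$ of $J$ in level $\beta$ with $J'\cap J_q=K_0$, where $J_0$ is identified with $K_0$ through $b_0$. Let $J_r$ be the free amalgam of $J_q$ and $J'$. By \ref{P.Closed}(iii), the sets $J_q$, $J'$, and $J'\cup K$ are closed in $J_r$. Put $n_r=n_q$, and copy the first $n$ entries of the new rows from $\rho$, replacing vertices by their labels. For $n\le i<n_q$, extend $s_q(\cdot,i)\rs K_0$ to a cover of $J'$. Let the missing values of $e_r$ be $0$.

Then $r\le q$. The conditions obtained in this way form a set in $L$ that is dense below $q_0$, so one of them belongs to $G$. The vertices labeled by its $J'$ form a realization of $\pi$ that extends $b_0$ and is free from $R$.
\end{proof}

With $\kappa=1$ this proves the consistency of the hypothesis of \ref{P.Hilbert}. From now on $\kappa=\omega_1$. The next argument follows \cite{Pin} and \cite{HS}.

\begin{Proposition}\label{P.DC}
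$M$ satisfies DC.
\end{Proposition}

\begin{proof}
First, $\bbP$ is ccc in $L$. Among uncountably many conditions, the $\Delta$-system lemma and the countability of each $\bbP_\beta$ give two, $p$ and $q$, with the following properties for some $\beta<\omega_1$: $n_p=n_q$, they agree on the levels below $\beta$, and they use no common level from $\beta$ on. Their union is a common extension. Thus $\omega_1$ is preserved in $L[G]$.

Let $T\in M$ be a nonempty tree of finite sequences without maximal nodes. It has an infinite branch in $L[G]$, which satisfies the Axiom of Choice. By (G1), the nodes of this branch all lie in $M_\beta$ for some $\beta<\omega_1$. The subtree $T\cap M_\beta$ belongs to $M$. It is well-orderable there, because all its nodes are definable from any one vertex of $A_\beta$. If it had no infinite branch in $M$, it would therefore have a rank function in $M$. This is impossible, since it has an infinite branch in $L[G]$.
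\end{proof}

The passage from $\omega$ to arbitrary sets goes through measurable cardinals, as in \cite{Bla}, and uses the small forcing argument of L\'evy and Solovay \cite{LS}.

\begin{Proposition}\label{P.Principal}
In $M$, every ultrafilter on every set is principal.
\end{Proposition}

\begin{proof}
By \ref{C.Support}, every set injects into $\theta\times2^\omega$ for some ordinal $\theta$. An ultrafilter on a product of two sets is principal if both its projections are. By \ref{C.Ultra}, it is therefore enough to consider an ultrafilter $\cU\in M$ on an ordinal $\theta$. Write $\cU=t(\gamma,w)$ with $w$ from $A_{<\beta}$ and $\beta<\omega_1$, and let $\dot\cU$ be the corresponding name.

Working in $L$, choose for each $p\in\bbP_\beta$ a set $X_p\subseteq\theta$ such that $p$ does not decide whether $X_p\in\dot\cU$, if there is one. Otherwise let $X_p=\emptyset$. Define $f\in L$ by $f(\xi)=\{p\in\bbP_\beta:\xi\in X_p\}$. Since $\bbP_\beta$ is countable, \ref{C.Ultra} shows that some fiber $Y$ of $f$ belongs to $\cU$. This fiber is in $L$.

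By \ref{L.Restrict}, some $p\in G\cap\bbP_\beta$ forces that $\dot\cU$ is, in $M$, an ultrafilter on $\theta$ containing $Y$. The set $Y$ is contained in $X_p$ or disjoint from it, so $p$ decides whether $X_p\in\dot\cU$. By the choice of $X_p$, the condition $p$ then decides membership in $\dot\cU$ for every subset of $\theta$ in $L$. Hence $\cU\cap L\in L$.

Every partition of $\theta$ into countably many pieces that lies in $L$ has a piece in $\cU$, since ultrafilters on $\omega$ are principal in $M$. So $\cU\cap L$ is a countably complete ultrafilter in $L$. There are no measurable cardinals in $L$ \cite{Sco}. Therefore $\cU\cap L$ contains a singleton, and $\cU$ is principal.
\end{proof}

\begin{Theorem}\label{T.Main}
If ZF is consistent, then so is ZF+DC together with all of the following statements.
\begin{enumerate}
\item[(i)] Every partial order extends to a linear order.
\item[(ii)] Every ultrafilter on every set is principal.
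\item[(iii)] There is no diffuse measure on $\omega$, and the Hahn--Banach Theorem fails.
\end{enumerate}
\end{Theorem}

\begin{proof}
Take $M$ with $\kappa=\omega_1$. It satisfies DC by \ref{P.DC} and (ii) by \ref{P.Principal}. It has a generic tower by \ref{P.Generic}, so it satisfies (i) by \ref{T.OE}, and (iii) by \ref{T.Measure} and \ref{C.Ultra}.
\end{proof}

\begin{para}
Applying (i) to the partial order associated with a preorder, we see that in $M$ every preorder extends to a total preorder that preserves its strict part. Such extensions are the prelinearizations of \cite{Ser} and \cite{FS1}. Thus all preorders can be prelinearized in a single model of ZF+DC without nonprincipal ultrafilters.
\end{para}

\section{Problems}\label{S.Problems}

Our proof removes ultrafilters by removing measures. The Hahn--Banach Theorem alone does not produce a nonprincipal ultrafilter either \cite{PS}, which suggests combining the two principles.

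\begin{Question}
Do OE and the Hahn--Banach Theorem together imply that there is a nonprincipal ultrafilter on $\omega$?
\end{Question}

In $M$ the family $(A_\beta)_{\beta<\omega_1}$ has no choice function. Such a function would well-order $A$ by \ref{D.Tower}(ii), and hence every set by \ref{C.Support}.

\begin{Question}
Does Theorem~\ref{T.Main} remain true if one adds the Axiom of Choice for families indexed by $\omega_1$?
\end{Question}

\end{document}
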